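\documentclass[oneside,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Area}{Area}

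\begin{document}

\title{De Giorgi's conjecture for the free boundary Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire classical solutions of the free boundary Allen--Cahn equation
\[
\Delta u=0\ \text{ in }\{|u|<1\},\qquad |\nabla u|=1\ \text{ on }\partial\{|u|<1\}.
\]
We prove that stable solutions are one-dimensional in $\R^n$ for $n\le7$, and that monotone solutions are one-dimensional for $n\le 8$. Both ranges are sharp. No bound on the energy growth or on the curvature is assumed. The proof uses the width of the gap between two transition layers, which is a supersolution of the Jacobi equation. Combining it with the tilt of the level sets, we show that a solution which is not one-dimensional would contain two almost flat families of layers that cross each other.
\end{abstract}

\maketitle

\section{Introduction}

Consider the phase transition energy with indicator potential,
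\[
J_\epsilon(u)=\int\epsilon|\nabla u|^2+\frac{\chi_{(-1,1)}(u)}{\epsilon},\qquad -1\le u\le1 .
\]
After rescaling to $\epsilon=1$, its critical points solve the free boundary Allen--Cahn equation
\begin{equation}\label{eq:FB}
\left\{\begin{alignedat}{2}\Delta u&=0&\quad&\text{in }\ \Omega:=\{|u|<1\},\\ |\nabla u|&=1&\quad&\text{on }\ \partial\Omega .\end{alignedat}\right.
\end{equation}
A continuous function $u:\R^n\to[-1,1]$ is a \emph{classical solution} if $\partial\Omega$ is a smooth hypersurface, $\Omega$ lies locally on one side of it, $u$ is smooth in $\overline\Omega$, and \eqref{eq:FB} holds. Let $\mathbf n$ be the outer normal of $\Omega$ and $H=-\Div\mathbf n$. The solution is \emph{stable} if
\begin{equation}\label{eq:stab}
Q(\xi):=\int_\Omega|\nabla\xi|^2-\int_{\partial\Omega}H\xi^2\ge0\qquad\text{for all }\xi\in C^{0,1}_c(\overline\Omega).
\end{equation}

For the classical equation $\Delta u=u^3-u$, De Giorgi \cite{DG} conjectured that bounded monotone solutions are one-dimensional if $n\le8$. The stable form of the conjecture asks the same of stable solutions if $n\le7$. The monotone case was settled for $n=2,3$ in \cite{GG,AC}, and for $n\le 8$ under a condition at infinity by Savin \cite{Savin}. Stable solutions were classified in $\R^4$ under an energy bound in \cite{FSS}, and in $\R^3$ without one in \cite{CFFFS,LLW}. A recent preprint \cite{OAI} proves both conjectures in their full range.

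The potential $\chi_{(-1,1)}$ goes back to Caffarelli and C\'ordoba \cite{CC}, and much less is known for it. Kamburov \cite{Kam} found monotone solutions in $\R^9$ that are not one-dimensional, and Liu, Wang and Wei \cite{LWW} found such minimizers in $\R^8$. Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS} classified stable solutions in $\R^3$ and monotone solutions in $\R^4$. An \cite{An} proved that transition layers with bounded curvature are uniformly $C^{2,\alpha}$ and almost minimal, and varifold limits were studied in \cite{AT}. For the one-phase Bernoulli problem, stable solutions are now classified up to dimension six \cite{CFFS,FRS,LZ}.

One feature separates \eqref{eq:FB} from the classical equation: its layers do not interact. Any union of disjoint parallel slabs of width two carries a stable solution, whose energy in $B_R$ can be as large as $R^n$. So large energy growth cannot by itself lead to a contradiction. One must also rule out heavy stacks of flat layers that are joined to a curved part by sparse necks.

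We prove both forms of the conjecture for \eqref{eq:FB}.

\begin{theorem}\label{thm:stable}
Let $n\le7$ and let $u:\R^n\to[-1,1]$ be a classical stable solution of \eqref{eq:FB}. Then $u$ is one-dimensional. More precisely, either $u$ is constant, or $\Omega$ is a union of parallel slabs of width two and $u$ is affine in each of them.
\end{theorem}

\begin{theorem}\label{thm:monotone}
Let $n\le 8$ and let $u:\R^n\to[-1,1]$ be a nonconstant classical solution of \eqref{eq:FB} with $\partial_nu>0$ in $\Omega$. Then $u(x)=\max\{-1,\min\{1,e\cdot x-b\}\}$ for some unit vector $e$ and some $b\in\R$.
\end{theorem}

\begin{remark}
Both theorems are sharp, by \cite{LWW} and \cite{Kam}. We do not assume that $D^2u$ is bounded. This matters for $n\ge7$, where the Bernoulli problem has singular minimizing cones \cite{DSJ}.
\end{remark}

\begin{remark}
The deep external inputs concern minimal hypersurfaces: the regularity theory of Schoen and Simon \cite{SS}, Simons' theorem on minimal graphs \cite{Simons}, and the stable Bernstein theorem. The last one is due to \cite{CL,CLMS,Maz} for $4\le n\le6$. For $n=7$ it is the recent preprint of Hong, Li and Wang \cite{HLW}, on which our results for $n=7,8$ therefore depend. We do not use \cite{OAI} or the classification of stable Bernoulli solutions.
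\end{remark}

The proof has four parts.

First, we prove an $\varepsilon$-regularity theorem for the tilt of the level sets, with no density assumption. It produces a discrete set of \emph{defects}, away from which the layers are almost minimal. We must show that there are no defects.

Second, we show that $R^{3-n}\int_{B_R}|D^2u|^2\to\infty$ around every defect. The dangerous scenario is an infinite chain of necks accumulating on a hyperplane. We exclude it with a harmonic function that is dominated by the height.

Third, let $d$ be the width of the gap between a layer and the next, plus a small constant. Since the phase $\{u=1\}$ is mean convex, $d$ is essentially a supersolution of the Jacobi equation, and it is bounded from below. The tilt $g$ with respect to a fixed direction is a subsolution. Hence
\[
g\Big(1-\frac{d}{Dg}\Big)_+^q
\]
is a good test function for stability. It must be modified near the defects, and for large $D$ the second part pays for the resulting errors. It follows that each defect is surrounded, at all scales, by closely spaced layers that are tilted with respect to any prescribed direction.

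Fourth, as $q\to\infty$ the test function concentrates on flat layers and becomes logarithmically subharmonic. Those layers must then cover a whole hyperplane. We run this argument twice, the second time prescribing the direction found the first time. The two hyperplanes cross, which level sets cannot do.

Several ideas are borrowed. The tilt inequality is due to Schoen (see \cite{SS}), with a diffuse form in \cite{SZ}, and De Giorgi iteration on the tilt is due to Bellettini \cite{Bel}. Bounding the number of bad balls by a projected stability inequality is a device of \cite{FSS,FRS,LZ}. Testing stability with the gradient of a harmonic function goes back to \cite{SY,CSZ}. The distance between sheets serves as a Jacobi field in \cite{CM,WW}. The estimates on regular layers in Section \ref{sec:layers} follow the idea of \cite{An}, which is to use the Dirichlet problem solved by a function of $|\nabla u|$.

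\subsection*{Notations}
Integrals are over $\Omega$ unless stated otherwise, and $|E|$ is the volume of $E\cap\Omega$. We write $X\lesssim Y$ for $X\le CY$. Constants depend only on $n$, unless we say otherwise.

\begin{center}
\begin{tabular}{p{2.2cm}p{10.5cm}}
$m$ & $n-1$\\
$v$, $\nu$, $P$ & $|\nabla u|$, $\nabla u/v$, $1-v^2$\\
$d\mu$ & $v^2\,dx$\\
$F_e$ & $|\nabla u-(e\cdot\nabla u)e|$, where $e$ is a unit vector or $e=0$\\
$\cA_e^2$ & $F_e\Delta F_e$ on $\{F_e>0\}$, and $0$ elsewhere\\
$V$, $S_e$ & $\cA_0^2/v^2=|\nabla\nu|^2$ and $\cA_e^2/v^2$\\
$\bA$ & second fundamental form\\
$\cZ$, $s$, $N$ & set of defects, distance to it, and its counting measure
\end{tabular}
\end{center}

\section{Stability and the tilt of the level sets}\label{sec:tilt}

On $\partial\Omega$ we have $\partial_{\mathbf n}\nabla u=H\nabla u$. If $\partial_nu>0$ in $\Omega$, then Hopf's lemma gives $\partial_nu>0$ in $\overline\Omega$, and $Q(\xi\,\partial_nu)=\int(\partial_nu)^2|\nabla\xi|^2$. Thus monotone solutions are stable. From now on $u$ is a nonconstant stable solution, and $\partial_8u>0$ in $\Omega$ if $n=8$. After adding dummy variables we may assume $4\le n\le 8$.

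Let $\varphi$ be a function of $\nabla u$ that is one-homogeneous near $\{v=1\}$. Then $\partial_{\mathbf n}\varphi=H\varphi$, and $Q(\varphi\eta)\ge0$ reads
\begin{equation}\label{eq:SZ}
\int\varphi\,\Delta\varphi\,\eta^2\le\int\varphi^2|\nabla\eta|^2 .
\end{equation}
Note that $\cA_e^2=F_e^2|\nabla\omega|^2$, where $\omega=(\nabla u-(e\cdot\nabla u)e)/F_e$. Since $D^2u$ is trace free,
\begin{equation}\label{eq:alg}
|D^2u|^2\le n\,\cA_0^2,\qquad |D^2u|\lesssim\cA_e+|\nabla v|\qquad\text{a.e.}
\end{equation}
For the second inequality, observe that $\cA_e$ controls all entries of $D^2u$ outside the $2\times2$ block spanned by $e$ and $\omega$. It therefore controls the trace of that block, and $\nabla v=D^2u\,\nu$ controls the rest.

\begin{lemma}\label{lem:basic}
\textup{(i)} We have $v\le1$ and $H\ge0$, and $\int_{B_r}|D^2u|^2\lesssim r^{n-2}$ for every ball $B_r$.

\textup{(ii)} The function $r\mapsto r^{-m}\int_{B_r(x)}(1+v^2)$ is nondecreasing.

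\textup{(iii)} If $\xi\in C_c^{0,1}(\overline\Omega)$ and $b=|\{\xi\ne0\}|$, then $\int|\xi|\lesssim\max\{b^{1/n},b^{1/m}\}\int|\nabla\xi|$.
\end{lemma}

\begin{proof}
(i) Apply Harnack's inequality and Hopf's barrier to $1\mp u$ in balls that touch $\partial\Omega$. This gives $v\lesssim1$. The function $w=(v^2-1)_+$ is subharmonic and vanishes on $\partial\Omega$, and $\Delta u^2\ge2$ on $\{w>0\}$. Hence
\[
\int w^2\eta^2\lesssim\int|\nabla(w\eta)|^2\lesssim\int w^2|\nabla\eta|^2 .
\]
The choice $\eta=e^{-c|x|}$ gives $w=0$. Thus $H=\partial_{\mathbf n}v\ge0$. The last claim is \eqref{eq:SZ} with $\varphi=v$.

(ii) The tensor $T=(1+v^2)I-2\nabla u\otimes\nabla u$ is divergence free and $T\mathbf n=0$. Moreover $\operatorname{tr}T\ge m(1+v^2)$ and $T\le(1+v^2)I$. Let $E\subset\Omega$, let $\Per(E;\cdot)$ be its perimeter relative to $\Omega$, and set $M(r)=r^{-m}\int_{E\cap B_r(x)}(1+v^2)$. Testing $T$ with the radial field centered at $x$ gives
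\begin{equation}\label{eq:mono}
M'(r)\ge-Cr^{-m}\Per(E;B_r(x)).
\end{equation}
Take $E=\Omega$.

(iii) By the coarea formula it suffices to treat $\xi=\one_E$. We have $\int_{\partial\Omega}|\xi|=\int\Div(|\xi|u\nabla u)$. So the Euclidean Sobolev inequality gives $\|\xi\|_{n/m}\lesssim\int|\nabla\xi|+|\xi|$. This proves the claim if $|E|\le b_0$, with $b_0$ small. Applied in unit balls, it also shows that the points $x\in E$ with $|E\cap B_2(x)|\le b_0$ have volume at most $C\Per(E)+|E|/2$.

For the other points we argue as in \cite{MS}. Let $\rho=C|E|^{1/m}$, so that $M(r)\le M(2)/4$ for $r\ge\rho$. There is $r\in[2,\rho]$ with $|E\cap B_{5r}(x)|\lesssim\rho\Per(E;B_r(x))$, since otherwise \eqref{eq:mono} would give $\sup_{r\ge2}M\le\frac12\sup_{r\ge2}M$. Vitali's covering lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $r_j$ be bounded, and suppose that $u_j=(u(x_j+r_j\,\cdot)-u(x_j))/r_j$ converges locally uniformly to $w$. Let $\alpha<\beta$ be the limits, possibly infinite, of $(\mp1-u(x_j))/r_j$, and let $U=\{\alpha<w<\beta\}$. Then $\nabla u_j\to\nabla w$ in $L^2_{\rm loc}$. If $\cA_e(w)\equiv0$ in $U$ for a unit vector $e$, then $w$ is affine on each component of $U$, with slope $1$ unless $U=\R^n$.
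\end{lemma}

\begin{proof}
The convergence is smooth in $U$. Near $\{w=\beta\}$ let $\beta_j=(1-u(x_j))/r_j$. The identity $\int|\nabla u_j|^2\eta=\int(\beta_j-u_j)\nabla u_j\cdot\nabla\eta$ holds also in the limit, which gives strong convergence. The same applies near $\{w=\alpha\}$.

Let $U_0$ be a component of $U$. If $\cA_e(w)\equiv0$, then by analyticity $w|_{U_0}$ depends on only two variables. By \eqref{eq:SZ} and Fatou's lemma, $\int_{U_0}|D^2w|^2\eta^2\lesssim\int_{\R^n}|\nabla\eta|^2$. Take a logarithmic cutoff in these two variables, times a very wide cutoff in the others. We get $D^2w=0$ in $U_0$.

Suppose $U_0\neq\R^n$. Then the slope $\lambda$ is positive and $U_0$ has a boundary hyperplane $\Pi$, say in $\{w=\beta\}$. Extend $P_j=1-|\nabla u_j|^2$ by zero outside the transition set of $u_j$. By Lemma \ref{lem:basic}(i), $P_j$ converges weakly in $H^1_{\rm loc}$ to some $P_\infty\ge0$, which equals $1-\lambda^2$ in $U_0$. We have $\int\nabla u_j\cdot\nabla(P_j\eta)=0$, and hence $\int\nabla w\cdot\nabla(P_\infty\eta)=0$. On the other hand $-\Delta w\ge\lambda\cH^m|_\Pi$ near $\Pi$. So the trace $1-\lambda^2$ of $P_\infty$ on $\Pi$ is zero.
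\end{proof}

\begin{lemma}\label{lem:gap}
For each $\delta\in(0,1/4)$ there are $K,k_0,c>0$ with the following property. If $\delta\le v(x)\le1-\delta$ and $r=\dist(x,\partial\Omega)$, then $r\lesssim1/\delta$, and for every unit vector $e$,
\[
\int_{B_{Kr}(x)\cap\{F_e>k_0\}}\cA_e^2\ge cr^{n-2},\qquad|B_{Kr}(x)\cap\{F_e>k_0\}|\ge cr^n .
\]
\end{lemma}

\begin{proof}
The bound on $r$ is the interior gradient estimate. Suppose that one of the inequalities fails along a sequence with $K\to\infty$ and $k_0,c\to0$, and rescale by $r$. The limit has $\cA_e\equiv0$ in $U$. By the gradient estimate $0\in U$, and $U\ne\R^n$ since there is a free boundary point at distance one. The slope at $0$ lies in $[\delta,1-\delta]$. This contradicts Lemma \ref{lem:compact}.
\end{proof}

\begin{proposition}[$\varepsilon$-regularity]\label{prop:eps}
For every small $k>0$ there are $\varepsilon,R_0>0$ such that, if $R\ge R_0$ and $|B_R(y)\cap\{F_e>k\}|\le\varepsilon R^m$ for a unit vector $e$, then $F_e\le6k$ in $B_{R/2}(y)$.
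\end{proposition}

\begin{proof}
Let $\hat v\in[v,1]$ be a smooth nondecreasing function of $v$, equal to $1/3$ for $v\le1/4$ and to $v$ for $v\ge1/2$. Put $G=F_e/\hat v$, so that $F_e\le G\le3F_e$. For small $k$ define
\[
\Phi(G)=(G-k)_+^2\Big(\frac1G+4k\Big),\qquad\varphi=\hat v\,\Phi(G),\qquad\xi=\big(\min\{G,\tfrac12\}-k\big)_+^2 .
\]
Let $\cB=\{1/4\le v\le1-\delta\}$, where $\delta$ is a small dimensional constant.

\emph{Step 1: a pointwise inequality.} On $\{G>k\}$ we have
\[
\Delta\varphi=\Phi'\Delta F_e-(G\Phi'-\Phi)\Delta\hat v+\hat v\,\Phi''|\nabla G|^2,
\]
with $\Phi'\ge1-k/G$, $\Phi''\ge8k$, and $G\Phi'-\Phi=2k(1-k/G)+4k(G^2-k^2)$. The middle term vanishes where $v\le 1/4$, and is $O(k|D^2u|^2)$ in $\cB$. Where $v>1-\delta$, write $G=\sin\theta$. Then $v\Delta v=\cA_e^2+v^2|\nabla\theta|^2$, and so
\[
\Delta\varphi\ge\Big(1-\frac kG\Big)\frac{\cA_e^2}{2F_e}+kv(6-12G^2)|\nabla\theta|^2 .
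\]
Altogether,
\begin{equation}\label{eq:pt}
\varphi\Delta\varphi\ge c\,\cA_e^2\one_{\{G\ge2k\}}+ck|\nabla\xi|^2-Ck|D^2u|^2\big(\one_\cB+\one_{\{v>1-\delta,\ G>1/2\}}\big).
\end{equation}

\emph{Step 2: the last term.} Let $\beta=\beta(G)$ vanish for $G\le1/4$ and equal $1$ for $G\ge1/2$. Test $-\Delta P=2|D^2u|^2$ with $\min\{P,4\delta-P\}_+\beta^2\eta^2$. Note that $\{2\delta\le P\le4\delta\}\subset\cB$. By \eqref{eq:alg}, the integral $I=\int_{\{P<4\delta\}}|D^2u|^2\beta^2\eta^2$ satisfies
\[
I\lesssim\int\cA_e^2\beta^2\eta^2+\int_\cB|D^2u|^2\eta^2+\delta I+\delta\int\big(|\nabla\xi|^2\eta^2+\beta^2|\nabla\eta|^2\big).
\]
Fix $\delta$ small, and then take $k$ small. From \eqref{eq:SZ} and \eqref{eq:pt} we obtain
\[
\int\big(\cA_e^2\one_{\{G\ge2k\}}+k|\nabla\xi|^2\big)\eta^2\lesssim\int_{\{G>k\}}|\nabla\eta|^2+k\int_\cB|D^2u|^2\eta^2 .
\]

\emph{Step 3: the set $\cB$.} Choose disjoint balls $B^i=B_{Kr_i}(x_i)$ as in Lemma \ref{lem:gap}, centered in $\cB\cap\operatorname{supp}\eta$, such that the balls $5B^i$ cover this set. By Lemmas \ref{lem:basic}(i) and \ref{lem:gap},
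\[
\int_{5B^i}|D^2u|^2\eta^2\lesssim r_i^{n-2}\inf_{B^i}\eta^2+r_i^n\|\nabla\eta\|_\infty^2\lesssim\int_{B^i\cap\{G>k_0\}}\big(\cA_e^2\eta^2+\|\nabla\eta\|^2_\infty\big).
\]
For small $k$ the first term is absorbed, and
\begin{equation}\label{eq:cacc0}
k\int|\nabla\xi|^2\eta^2\lesssim\|\nabla\eta\|_\infty^2\,\Big|\{G>k\}\cap\Big(\operatorname{supp}\eta\cup\bigcup_iB^i\Big)\Big| .
\end{equation}

\emph{Step 4: iteration.} Take the levels $k_j=(6-3\cdot2^{-j})k$ and the radii $R_j'=(1+2^{-j})R/2$. Let $Y_j=R^{-m}|\{G>k_j\}\cap B_{R_j'}(y)|$, so that $Y_0\le\varepsilon$. Let $\eta_j$ be a cutoff equal to $1$ on $B_{R'_{j+1}}$ and supported in the ball of radius $(R_j'+R'_{j+1})/2$. Suppose that the balls of Lemma \ref{lem:gap} centered in $\cB\cap\operatorname{supp}\eta_j$ lie in $B_{R_j'}$. Then \eqref{eq:cacc0} and Lemma \ref{lem:basic}(iii), applied to $\xi\eta_j$, give $Y_{j+1}\le C_k8^jY_j^{1+1/n}$.

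The supposition holds for $j=0$ if $R_0$ is large. If it holds for $j$, Lemma \ref{lem:gap} bounds the radii of these balls by $CRY_j^{1/n}$. For small $\varepsilon$ we thus get by induction both $Y_j\le8^{-jn}\varepsilon$ and the supposition for $j+1$. Hence $F_e\le G\le6k$ in $B_{R/2}(y)$.
\end{proof}

\section{Defects and regular layers}\label{sec:layers}

Call a hypersurface in $\R^n$ \emph{admissible} if it is two-sided, minimal and stable and if, when $n=8$, each of its components is either vertical ($\nu_8\equiv0$) or a graph over a domain of $\R^7$. A stable minimal hypersurface that is a smooth limit of graphs in the direction $x_8$ is admissible, by the maximum principle for $\nu_8$.

\begin{lemma}\label{lem:min}
\textup{(a)} An admissible hypersurface $\Sigma$ satisfies $|\bA|\le C/\dist_\Sigma(\cdot,\partial\Sigma)$. In particular it is flat if it is complete.

\textup{(b)} Let $\Sigma$ be admissible and embedded, and suppose that it has locally finite area and is stationary in an open set $U$. If $\cH^{m-2}(U\cap\overline\Sigma\setminus\Sigma)=0$, then $\overline\Sigma\cap U$ is smooth and admissible.
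\end{lemma}

\begin{proof}
(a) By point picking, it suffices to show that a complete connected $\Sigma$ with bounded curvature is flat. For $n\le7$ this is the stable Bernstein theorem \cite[Corollary 1.2]{HLW}, which also covers vertical $\Sigma\subset\R^8$.

Let $\Sigma$ be a graph over $U\subset\R^7$. If $U=\R^7$, it is flat by \cite{Simons}. Otherwise let $z\in\partial U$. The curvature bound forces $\nu_8\to0$ at points whose projections tend to $z$. Vertical translates of $\Sigma$ through these points converge to a complete vertical hypersurface, hence to a hyperplane $\Pi\times\R$ with $z\in\Pi$. Since $\nu_8$ is locally bounded below over $U$, we have $\Pi\cap U=\emptyset$. Thus $U$ is convex. Being calibrated in $U\times\R$, the graph is area minimizing, and it lies in a half-space. So it is a hyperplane \cite{BG}, necessarily vertical, which is absurd.

(b) By \cite[Theorems 1--3]{SS}, the singular set has dimension at most $n-8$ and is empty for $n\le7$, and a point with a planar tangent cone is regular. If $n=8$, any tangent cone is smooth away from its vertex, and $\nu_8$ has a sign on each component of its link. Where $\nu_8>0$, integrating $\Delta\nu_8+|\bA|^2\nu_8=0$ gives $\bA=0$. Where $\nu_8\equiv0$, the component is translation invariant, hence smooth at the vertex. So the cone is a hyperplane.
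\end{proof}

Fix a small constant $k_1$ and a large constant $R_0$, to be chosen in the next proof. Let $\cZ$ be a maximal $1$-separated subset of
\[
\Big\{y\in\R^n:\ \sup_{\Omega\cap B_{R_0}(y)}F_e>6k_1\ \text{ for every unit vector }e\Big\}.
\]
We call its points \emph{defects}, and put $s=\dist(\cdot,\cZ)$ and $N(E)=\#(\cZ\cap E)$. Let $\bB_\rho(x)$ denote the balls of the path metric of $\overline\Omega$, and let $M=\partial\Omega\cap\{u=1\}$.

\begin{lemma}\label{lem:layers}
There are $L,\varepsilon,c,c_0>0$ such that the following holds.

\textup{(i)} For all $z\in\cZ$, all unit vectors $e$ and all $R\ge L$,
\begin{equation}\label{eq:defect}
|B_R(z)\cap\{F_e>k_1\}|\ge\varepsilon R^m,\qquad\int_{B_L(z)}\cA_e^2\ge c .
\end{equation}

\textup{(ii)} In $\overline\Omega\cap\{s\ge L\}$ we have $v\ge1/2$ and $|D^2u|\lesssim1/s$. Each gradient line through this set joins $\{u=-1\}$ to $M$ and has length at most $4$.

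\textup{(iii)} Let $a(x)=\sup_{\bB_{\log^2s}(x)}|D^2u|+s^{-50}$, so that $a\lesssim1/s$. Let $s(x)\ge L$, and let $\bar x\in M$ be the endpoint of the gradient line through $x$. Then $P+|\nabla P|+|D^2P|\lesssim a^2$ at $x$, and
\begin{equation}\label{eq:exp}
S_e\ge\frac V{2m}-Ca^4,\qquad V(x)\le1.001|\bA(\bar x)|^2+Ca^4,\qquad 2c_0|\bA(\bar x)|^2-Ca^4\le H(\bar x)\le Ca^2 .
\end{equation}
\end{lemma}

\begin{proof}
(i) The first inequality is Proposition \ref{prop:eps}. If the second failed along a sequence with $L\to\infty$ and $c\to0$, Lemma \ref{lem:compact} would apply to translates of $u$. The components of $U$ would be disjoint slabs, hence parallel. So $F_{e'}\to0$ in $L^2_{\rm loc}$ for some $e'$, against the first inequality.

(ii) Let $\delta>0$ be small, and then choose $k_1$ small and $R_0$ large. If $s(x)>1$, Lemma \ref{lem:gap} shows that $v$ omits the interval $[\delta,1-\delta]$ in $B_{R_0/2}(x)$. Thus each component of $\Omega\cap B_{R_0/2}(x)$ has either $v<\delta$, in which case it is the whole ball, or $v>1-\delta$.

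Suppose $v(x)<\delta$ with $r=s(x)$ large. Then $B_{r-2}(x)\subset\Omega$, so $v\lesssim1/r$ in $B_{r/2}(x)$. Let $z$ be the defect nearest to $x$. By Lemmas \ref{lem:gap} and \ref{lem:basic}(i) and Vitali's lemma, $|B_{2r}(z)\cap\{k_1/2\le v\le k_1\}|\lesssim r^{n-2}$. Extend $v$ by $1$ outside $\Omega$ and truncate it at the levels $k_1/2$ and $k_1$. The gradient of the resulting function has $L^1$ norm at most $Cr^{n-2}$ in $B_{2r}(z)$. The relative isoperimetric inequality gives $|B_{2r}(z)\cap\{v>k_1\}|\lesssim r^{m-1/m}$, contradicting (i). If $\cZ=\emptyset$, then $v(x)<\delta$ would make $u$ constant.

So $v>1-\delta$ and $F_e\le6k_1$ near any point with $s\ge L$, for some $e$. There each component of $\Omega$ is a slab between two flat free boundaries. By the regularity of flat free boundaries \cite{DS,KN}, they are uniformly smooth, and $|D^2u|$ is as small as we wish. In such slabs,
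\begin{equation}\label{eq:lin}
\|D^2u\|_{C^1(\bB_1(x))}\lesssim\|D^2u\|_{L^2(\bB_{10}(x))},\qquad\|P\|_{C^2(\bB_1(x))}\lesssim\sup_{\bB_\rho(x)}|D^2u|^2+e^{-c\rho}
\end{equation}
for $\rho\ge20$. For the first estimate, apply Schauder theory and Poincar\'e's inequality to the Robin problem solved by the components of $\nabla u$ orthogonal to its mean value; then use $\Delta u=0$. For the second, let $b$ be the supremum. The function $P-Cb(1-u^2)$ is subharmonic and vanishes on $\partial\Omega$. Its positive part therefore decays exponentially in the distance to $\partial\bB_\rho(x)$, and Schauder's estimate applies.

If the bound $|D^2u|\lesssim1/s$ failed for a sequence of choices with $\delta,k_1\to0$, point picking would give $x_j$ with $b_j=|D^2u(x_j)|\to0$ and $|D^2u|\le2b_j$ on $\bB_{j/b_j}(x_j)$. By \eqref{eq:lin}, the level sets there have mean curvature $O(b_j^2)$ in $C^1$, and $|\bA(x_j)|=b_j+O(b_j^2)$. Dilated by $b_j$, the level sets through $x_j$ converge in $C^2$ to a complete minimal hypersurface with $|\bA(0)|=1$. It is stable, because $Q(v\xi)=\int(|\nabla\xi|^2-V\xi^2)d\mu$ and we may take $\xi$ constant along gradient lines. This contradicts Lemma \ref{lem:min}(a).

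(iii) The bounds on $P$ and the upper bound on $H$ follow from \eqref{eq:lin}. Hence the level sets have mean curvature $O(a^2)$, and $|D^2u|=|\bA|+O(a^2)$. Their second fundamental form changes by $O(a^2)$ along a gradient line, since its derivative is $O(|\bA|^2+|D^2P|+|\nabla P|^2)$. This gives the second inequality in \eqref{eq:exp}.

Next, $S_0=V$, while for a unit vector $e$ we have $S_e=V-|\nabla\theta|^2$ with $\sin\theta=F_e/v$. Here $|\nabla\theta|=|\bA\tau|+O(a^2)$ for a unit tangent vector $\tau$. A trace free $\bA$ satisfies $|\bA\tau|^2\le\frac{m-1}m|\bA|^2$, and the first inequality follows.

Finally, $P\ge0$ solves $-\Delta P=2|D^2u|^2$ and $H=|\nabla P|/2$ on $\partial\Omega$. So $H(\bar x)\gtrsim\int_{\bB_{20}(\bar x)\cap\{|u|<1/2\}}|D^2u|^2$. By the variation of $\bA$ along gradient lines and by \eqref{eq:lin}, this integral is at least $c|\bA(\bar x)|^2-Ca^4$.
\end{proof}

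If $\cZ=\emptyset$, then (ii) gives $D^2u=0$ in $\Omega$. The rest of the paper shows that $\cZ\ne\emptyset$ is impossible.

\section{Level sets do not cross}\label{sec:walls}

Flat layers may be punctured by defects, so we need a notion of barrier that tolerates holes. Given an orthonormal frame $e_1,\dots,e_n$, a \emph{slice} is a $2$-plane parallel to $e_1$ and $e_n$. Slices are parametrized by $\R^{m-1}$.

\begin{definition}
A hyperplane $\Pi$ is a \emph{$\sigma$-wall} in $B_r(y)$ if there is $\ell\in(0,r]$ with the following property. For every frame with $e_n\perp\Pi$, all slices outside a set of measure $\sigma r^{m-1}$ satisfy: for each point $x\in\Pi\cap B_r(y)$ of the slice, the slice contains an arc of a level set of $u$ which is a graph of height at most $\sigma\ell$ over the segment $[x-\ell e_1,x+\ell e_1]$, and along which $\nu$ is within an angle $\sigma$ of $\pm e_n$.
\end{definition}

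A $\sigma$-wall in $B_r(y)$ is a $\sigma(r/r')^m$-wall in every ball $B_{r'}(y')\subset B_r(y)$.

\begin{lemma}\label{lem:cross}
Two $\sigma$-walls in $B_r(y)$ that meet $B_{\sigma r}(y)$ make an angle at most $C\sigma$.
\end{lemma}

\begin{proof}
Suppose that the angle $\alpha$ is much larger than $\sigma$. Then $\Pi_1\cap\Pi_2$ meets $B_{r/4}(y)$. Choose frames with the same vectors $e_2,\dots,e_m$, parallel to $\Pi_1\cap\Pi_2$. Some slice that is exceptional for neither wall contains a point $x\in\Pi_1\cap\Pi_2\cap B_{r/2}(y)$. Say $\ell_1\ge\ell_2$. The arc of the first wall centered at $x$ crosses $\Pi_2$ transversally at a point $x'\in B_r(y)$. It then meets the arc of the second wall centered at $x'$. At the common point, $\nu$ is within $\sigma$ of both normal lines, a contradiction.
\end{proof}

Let $\kappa:\Omega\to\R$ be locally Lipschitz, possibly zero, and put $f=(\nabla u,\kappa)$.

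\begin{lemma}\label{lem:flow}
Let $k,\sigma\in(0,1)$ and let $\tau>0$ be small in terms of them. Let $E\subset\Omega\cap B_{\sigma r/2}(y)$, and suppose that on $E$ we have $v\ge k$, $|\kappa|\le8$, and $|\nu-\nu_0|\le\tau$ for a unit vector $\nu_0$. Then either the hyperplane through $y$ normal to $\nu_0$ is a $\sigma$-wall in $B_r(y)$, or
\begin{equation}\label{eq:flow}
|E|\le C'r\int_{B_{Cr}(y)\cap\{\dist(f,f(E))<\tau\}}\Big(|\nabla f|-\frac1{C'r}\Big)_+ .
\end{equation}
Here $C$ is dimensional and $C'=C'(k,\sigma,\tau)$.
\end{lemma}

\begin{proof}
Splitting $E$ into boundedly many pieces, we may assume that $f(E)$ has diameter at most $\tau$. Let $U=\{\dist(f,f(E))<\tau\}$, and take a frame with $e_n=\nu_0$. In $U$ the fields $e_i-(\partial_iu/\partial_nu)e_n$, for $i\le m$, have slope $O(\tau/k)$. Their flows preserve $u$, so they stay in $\Omega$. They also preserve the measure $\partial_nu\,dx$.

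Given $x\in E$ and a slice that meets $B_r(y)$, follow the fields with $i=2,\dots,m$ in turn until the slice is reached. Then follow the field with $i=1$ in both directions, across $B_{3r}(y)$. If this path stays in $U$, its last leg is the required arc, with $\ell=r$. Otherwise $f$ varies by at least $\tau$ along a path in $U$ of length at most $Cr$. The integral of $(|\nabla f|-1/(C'r))_+$ along that path is then at least $\tau/2$.

Integrate over $x\in E$ and over the slices, and use the invariance of the measure. If \eqref{eq:flow} fails, the slices for which every $x\in E$ fails have measure at most $\sigma r^{m-1}$.
\end{proof}

Given $k$, fix $\sigma_k$ so small that the angle in Lemma \ref{lem:cross} is at most $k/4$. A unit vector $e$ is \emph{$k$-adapted} to $B_r(y)$ if every $\sigma_k$-wall in $B_r(y)$ through $y$ has its normal within an angle $k/2$ of $\pm e$. Lemmas \ref{lem:cross} and \ref{lem:flow} give the following.

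\begin{corollary}\label{cor:adapt}
Every ball has a $k$-adapted direction. If some $\sigma_k$-wall in $B_r(y)$ meets $B_{\sigma_kr}(y)$, then every $e$ within an angle $k/4$ of its normal is $k$-adapted. If $e$ is $k$-adapted to $B_r(y)$, then \eqref{eq:flow} holds for every $E\subset B_{\sigma_kr/2}(y)\cap\{F_e>k,\ |\kappa|\le8\}$.
\end{corollary}

We shall add up \eqref{eq:flow} over scales by means of
\begin{equation}\label{eq:sum}
\sum_{\rho\text{ dyadic}}\frac1\rho\Big(b-\frac1{C'\rho}\Big)_+\lesssim C'b^2\qquad(b\ge0).
\end{equation}

\section{Growth of the curvature near a defect}\label{sec:growth}

\begin{proposition}\label{prop:growth}
We have $\displaystyle\inf_{z\in\cZ}R^{2-m}\int_{B_R(z)}|D^2u|^2\to\infty$ as $R\to\infty$.
\end{proposition}

\begin{proof}
Suppose that this quantity stays bounded along $z_j\in\cZ$ and $R_j\to\infty$. Rescale $B_{R_j}(z_j)$ to $B_1$, keeping $\nabla u$ unchanged, and normalize volumes so that a flat layer has volume comparable to its area. Then $\int_{B_1}|D^2u_j|^2$ is bounded.

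Along a subsequence, the defects converge to a closed set $S\ni0$. By Lemma \ref{lem:layers}, the layers converge in $B_1\setminus S$ to a minimal lamination. The tangent plane of a leaf is then, for every $\sigma$, a $\sigma$-wall in small balls around the point of tangency, once $j$ is large. In this proof $\kappa=0$.

\emph{Step 1: $S$ is small.} Cover $S\cap B_{1/2}$ by $N_\rho$ balls of radius $\rho$ centered on $S$, with bounded overlap. In each ball apply \eqref{eq:defect} and Corollary \ref{cor:adapt}, with an adapted direction. This gives
\[
N_\rho\,\rho^{m-2}\lesssim\liminf_j\frac1\rho\int_{B_1}\Big(|D^2u_j|-\frac1{C\rho}\Big)_+ .
\]
By \eqref{eq:sum}, $\sum_\rho N_\rho\rho^{m-2}<\infty$. Hence $\cH^{m-2}(S\cap B_{1/2})=0$.

\emph{Step 2: hyperplanes and chambers.} Pass to a subsequence along which the volume of $\{v>1/2,\ (x,\nu)\in O\}$ converges in $[0,\infty]$, for all $O$ in a countable base of open sets. Call $(y,\nu_0)$ \emph{heavy} if the limit is infinite for all its neighborhoods. The right side of \eqref{eq:flow} is bounded. So there is a ball $B$ centered at $0$ with the following property. For each heavy pair with $y\in\overline B$, the hyperplane through $y$ normal to $\nu_0$ is a $\sigma$-wall in $2B$, for every $\sigma$ and all large $j$.

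Let $\cP$ be the closed family of these hyperplanes. By Lemma \ref{lem:cross}, they are disjoint in $B$ and no leaf meets one of them transversally. By the maximum principle, each leaf lies in one of them or avoids them all.

Let $G$ be a component of $B\setminus\bigcup\cP$. It is convex. The set $\{v\le1/2\}$ lies within bounded distance of the defects before rescaling, so its volume tends to zero by \eqref{eq:defect}. Thus the volumes are locally bounded in $G$, and by Lemma \ref{lem:basic}(ii) they are locally $O(\rho^m)$ in balls of radius $\rho$.

The lamination is therefore a properly embedded hypersurface in the simply connected set $G\setminus S$, and the convergence to it has finite multiplicity. It is admissible, and it is stationary across $S$. By Lemma \ref{lem:min} its closure $\Sigma$ in $G$ is smooth, with $|\bA|\lesssim1/\dist(\cdot,\partial G)$ and $\int_\Sigma|\bA|^2<\infty$. By \eqref{eq:defect}, $S\cap G\subset\Sigma$.

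We claim that the components of $\Sigma$ are complete in $B$. This is a local question near a point $y\in\partial G\cap B$. Near $y$ the chamber is a half-space, say $\{h>0\}$ with $h=x_n$, bounded by $\Pi\in\cP$. Let $C_\rho=B'_\rho\times(-\rho,\rho)$ be a small cylinder centered at $y$. We must show that, in some smaller cylinder, no component of $\Sigma$ accumulates on $\Pi$.

Put $g=|\nabla^\Sigma h|$, and from now on let $S$ denote $S\cap\Pi$. The direction $e_n$ is adapted to small balls centered on $\Pi$. So Corollary \ref{cor:adapt} and \eqref{eq:sum} give
\begin{equation}\label{eq:tiltarea}
\Area\big(\Sigma\cap C_\rho\cap\{g>k,\ h<t\}\big)=o(t^2)\quad\text{as }t\to0,\qquad\text{for every }k>0 .
\end{equation}

\emph{Step 3: a union $\Sigma'$ of components of $\Sigma\cap C_\rho$ that does not accumulate on $\Pi\setminus S$ does not accumulate on $\Pi\cap C_{\rho/4}$.} Let $\beta_1=\beta_1(g)$ equal $1$ for $g\le1/4$ and $0$ for $g\ge1/2$. Let $\beta_2=\beta_2(h)$ equal $1$ for $h\le\rho/4$ and $0$ for $h\ge\rho/2$. Let $\varrho(x')$ be the sum of $\beta_1^2\beta_2^2$ over the points of $\Sigma'$ above $x'$. Off $S$ this sum is locally finite, and
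\[
\int_{B'_{\rho/2}}|\nabla\sqrt\varrho|^2\lesssim\int_\Sigma|\bA|^2+\rho^{-2}\Area(\Sigma\cap C_{\rho/2}\cap\{h>\rho/4\})<\infty .
\]
Since $S$ is removable for $H^1$, we get $\varrho\in W^{1,1}(B'_{\rho/2})$. With \eqref{eq:tiltarea}, this shows that $\Sigma'$ has finite area in $C_{\rho/4}$.

Next, $\Sigma'$ is stationary in $C_{\rho/4}$. Indeed, split a test field $X$ as $(1-\beta_1^2)X+\beta_1^2X$. Cut off the first part in $\{h<t\}$; the error tends to zero by \eqref{eq:tiltarea}. Multiply the second part by $\zeta(x')\beta_3(\varrho/K)$, where $\zeta$ vanishes near $S$ and $\beta_3$ is a cutoff from $1$ to $0$ on $[1,2]$. The error is at most
\[
CK\int|\nabla\zeta|+C\int_{\{\varrho>K\}}|\nabla\varrho| ,
\]
and we let first $\zeta\to1$ in $W^{1,1}$ and then $K\to\infty$. By Lemma \ref{lem:min}(b), the closure of $\Sigma'$ is smooth. By the maximum principle it does not touch $\Pi$.

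\emph{Step 4: the case where $\Sigma$ accumulates on $\Pi\setminus S$.} The set $B'_\rho\setminus S$ is connected and simply connected, and the curvature is locally bounded near it. So over each of its compact subsets, $\Sigma$ contains graphs $\Gamma$ with arbitrarily small $C^1$ norm. We show that these graphs detach from the rest of $\Sigma$. Constants may depend on $\rho$, which we first decrease slightly.

A \emph{cut} in $C_r$ is a Lipschitz function $\chi:\Sigma\cap C_r\to[0,1]$ that vanishes on $\{h<\delta\}$ for some $\delta>0$. Its size is
\[
X=\int|\nabla\chi|^2+\Area\{0<\chi<1\}.
\]
Since $\cH^{m-2}(S)=0$, we get a cut $\chi_0$ in $C_\rho$ of arbitrarily small size $X_0$ by taking a cutoff around $S$ on one graph $\Gamma$, and zero elsewhere.

Let $\chi$ be a cut in $C_r$ of size $X\le1$. Let $w$ be its harmonic replacement, obtained as the limit of the replacements on $\{h>\delta'\}$ as $\delta'\to0$. Since $h$ is harmonic, $0\le w\le\min\{1,h/\delta\}$. Also $\int|\nabla w|^2\le X$, and $\|w-\chi\|^2_{2m/(m-2)}\lesssim X$ by the Michael--Simon inequality \cite{MS}. We claim that, for $r'<r$,
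\begin{equation}\label{eq:CSZ}
\|\nabla w\|^2_{L^{2m/(m-2)}(\Sigma\cap C_{r'})}\lesssim(r-r')^{-2}X .
\end{equation}

The formulas of Bochner and Gauss give $\Delta|\nabla w|\ge-\frac{m-1}m|\bA|^2|\nabla w|$. Hence $\phi=(|\nabla w|-\varepsilon)_+$ satisfies
\[
\phi\Delta\phi\ge-\Big(1-\frac1{2m}\Big)|\bA|^2\phi^2-C\varepsilon^2|\bA|^2 .
\]
By stability, for compactly supported $\xi$ with $0\le\xi\le1$,
\begin{equation}\label{eq:CSZ2}
\int|\nabla(\phi\xi)|^2\lesssim\int\phi^2|\nabla\xi|^2+\varepsilon^2\int|\bA|^2 .
\end{equation}
We have to remove a cutoff near $\Pi$. From $|\bA|\lesssim1/h$ and $w\le h/\delta$ we get $|\nabla w|\lesssim1/\delta$ near $\Pi$, away from the boundary of $C_r$. If $g\le k$ on the intrinsic ball of radius $h(x)/(2k)$ around $x$, this ball is a flat minimal graph at heights comparable to $h(x)$, and then $|\nabla w(x)|\lesssim k/\delta$.

Take $k=c\varepsilon\delta$. Each point $x$ of $\{\phi>0\}$ near $\Pi$ is thus joined to a point with $g\ge k$ by a path of length at most $h(x)/(2k)$, at heights comparable to $h(x)$. The geometry is bounded at the scale $h$, so
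\[
\Area\{\phi>0,\ t<h<2t\}\le C_k\Area\{g>k/2,\ h<4t\}=o(t^2).
\]
Hence in \eqref{eq:CSZ2} we may take for $\xi$ a cutoff between $C_{r'}$ and $C_r$. Letting $\varepsilon\to0$ and using \cite{MS} proves \eqref{eq:CSZ}.

Now $\chi'=\min\{1,(3w-1)_+\}$ is again a cut. The sets $\{1/6<w<5/6\}$ and $\{\chi'\neq\chi\}$ have area at most $CX$. We estimate $\int|\nabla\chi'|^2$ by H\"older's inequality and \eqref{eq:CSZ}. We estimate $\Area\{0<\chi'<1\}$ by applying \cite{MS} to a bump function of $w$, times a cutoff. The size of $\chi'$ in $C_{r'}$ is therefore at most
\[
C(r-r')^{-6}X^{1+2/m}.
\]
Iterate, with radii decreasing geometrically to $\rho/2$. If $X_0$ is small, the cuts converge in $L^1$ to the indicator function of a union $\Sigma'$ of components of $\Sigma\cap C_{\rho/2}$, and $\|\one_{\Sigma'}-\chi_0\|_{L^1}\lesssim X_0$.

In particular $\Sigma'$ has finite area, so it does not accumulate on $\Pi\setminus S$. By Step 3 and Lemma \ref{lem:min}(a), it is complete and has bounded curvature near $y$. It contains most of $\Gamma$. So it contains an entire graph over a fixed disc $B'_{c\rho}$, and this graph is as close to $\Pi$ as we wish.

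Every component of $\Sigma$ near $y$ coincides with, or lies above, one of these positive graphs. Together with Step 3, this proves the claim of Step 2.

\emph{Step 5: conclusion.} By Lemma \ref{lem:min}(a), the hyperplanes of $\cP$ and the components of the hypersurfaces $\Sigma$ have uniformly bounded curvature near $0$. They are disjoint, and they cover the leaves and the original set $S$. So in some ball $B_\rho$ their normals are within $k_1/4$ of $\pm e$, for a fixed $e$.

Their tangent planes are walls in small balls, also at points of $S$, because almost every slice misses $S$. Thus $e$ is $k_1$-adapted to small balls centered on $S\cap B_\rho$. By Corollary \ref{cor:adapt}, the part of $\{F_e>k_1\}\cap B_{\rho/2}$ within distance $t$ of $S$ has volume $O(t^2)$ for large $j$. The remaining part is empty for large $j$. Letting $t\to0$ contradicts \eqref{eq:defect}.
\end{proof}

\section{Key inequality for the gap between layers}\label{sec:key}

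For $x\in M$ with $s(x)\ge L$, let $d_0(x)\in(0,\infty]$ be the distance from $x$ to the next point of $M$ along the ray in the direction $\nu$. Put $d=d_0+c_0$, and extend $d$ to be constant along gradient lines. We increase $L$ if necessary.

By Lemma \ref{lem:layers}, the layers that meet $B_{cs}(x)$ are disjoint, almost parallel graphs with mean curvature $O(s^{-2})$. Their thicknesses and the gaps between them add up to at most $Cs$. Applying Harnack's inequality and the gradient estimate to the difference of two consecutive graphs, we find that $d$ is smooth where $d\le cs$, and
\begin{equation}\label{eq:d}
|\nabla d|\lesssim\frac ds\quad\text{where }d\le cs,\qquad\qquad\int_{B_r(x)}\min\{d,r\}\lesssim r^n\quad\text{for }r=cs(x).
\end{equation}

\begin{lemma}\label{lem:d}
If $c$ is small and $\psi\ge0$ is Lipschitz with compact support in $\{s\ge L,\ d\le cs\}$, then
\[
\int\nabla d\cdot\nabla\psi\,d\mu\ge\int\Big[0.998\,V d\,\psi-C\frac ds|\nabla d||\nabla\psi|-C\Big(\frac{|\nabla d|^2}s+a^4d\Big)\psi\Big]d\mu .
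\]
\end{lemma}

\begin{proof}
The next sheet of $M$ is the normal graph of $d_0$. With $\bA=D\nu$ we have $\operatorname{tr}\bA=-H$, and the area element of the graph is
\[
J=\det(I+d_0\bA)\sqrt{1+|(I+d_0\bA)^{-1}\nabla d_0|^2}.
\]
Increasing $d_0$ moves the graph out of the phase $\{u=1\}$, which is mean convex. Hence $\int_M(J_p\cdot\nabla\psi+J_d\psi)\ge0$, where $J_p$ and $J_d$ are the derivatives of $J$ with respect to $\nabla d_0$ and $d_0$. Now
\[
J_p=\nabla d+O\Big(\frac ds|\nabla d|\Big),\qquad J_d=-H-d_0|\bA|^2+O\Big(d_0H^2+\frac ds\,d_0|\bA|^2+\frac{|\nabla d|^2}s\Big).
\]
By \eqref{eq:exp}, $H-Cd_0H^2\ge H/2\ge c_0|\bA|^2-Ca^4$. This gives the inequality on $M$, with $0.999|\bA|^2$ in place of $0.998V$.

Finally, parametrize the layer by $M\times(-1,1)$ along gradient lines. Since $u$ is harmonic, $d\mu=d\cH^m\,du$. The metrics of the level sets differ from that of $M$ by $O(1/s)$. Apply the inequality to $\psi(\cdot,u)$, integrate in $u$, and use \eqref{eq:exp}.
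\end{proof}

Let $D$ be large. Let $\Theta$ be smooth and nondecreasing, equal to $\tau-10^{-4}\tau^2$ on $[0,10]$ and constant on $[20,\infty)$. Let $\chi$ be a cutoff equal to $0$ on $[0,\Lambda]$ and to $1$ on $[2\Lambda,\infty)$, where $\Lambda$ is a large dimensional constant. Define
\[
\kappa=\chi(s/D)\,\Theta(d/D),\qquad\vartheta=D/s,\qquad\bar d=\min\{d/D,1\}.
\]
On $\{s\ge2\Lambda D\}$ we have $\kappa\ge\kappa_0:=c_0/(2D)$. Write $\cL(\psi)=\int(\nabla\kappa\cdot\nabla\psi-V\kappa\psi)\,d\mu$.

Suppose that $\psi\ge0$ is supported in $\{s\ge2\Lambda D,\ \kappa\le8\}$. Apply Lemma \ref{lem:d} to $\Theta'\psi/D$. The concavity of $\Theta$ absorbs the terms in $|\nabla d|^2/s$, and we get
\begin{equation}\label{eq:outer}
\cL(\psi)\ge\int\Big[\Big(c|\nabla\kappa|^2-\frac{V\kappa}{100}-Ca^4\kappa\Big)\psi-C\kappa\vartheta|\nabla\kappa||\nabla\psi|\Big]d\mu .
\end{equation}
For general $\psi\ge0$, \eqref{eq:d} gives
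\begin{equation}\label{eq:shell}
|\cL(\psi)|\lesssim\int_{\{s\ge\Lambda D\}}\bar d\,\Big(\frac\psi{D^2}+\frac{|\nabla\psi|}D\Big).
\end{equation}

Let $e$ be a unit vector or zero, let $\lambda\in\{1,4,8\}$, and let $q\ge20$. Put
\[
g=\frac{F_e}v,\qquad t=\Big(1-\frac\kappa{\lambda g}\Big)_+,\qquad\varphi=g\,t^q,
\]
with $t=1$ where $\kappa=0$. On $\{g>0\}$ the tilt satisfies $v^{-2}\Div(v^2\nabla g)+Vg=S_e/g$, with zero Neumann data. The function $\varphi$ is convex and one-homogeneous in $(g,\kappa)$. So for every Lipschitz $\xi\ge0$ with compact support,
\begin{equation}\label{eq:id}
\begin{split}
\int\big(\nabla\varphi\cdot\nabla(\varphi\xi)-V\varphi^2\xi\big)d\mu={}&-\int\Big[t^{2q-1}\big(t+q(1-t)\big)S_e+q(q-1)g^2t^{2q-2}|\nabla t|^2\Big]\xi\,d\mu\\
&-\frac q\lambda\,\cL\big(g\,t^{2q-1}\xi\big).
\end{split}
\end{equation}
Where $\kappa=0$ we have $v\varphi=F_e$, and the identity is read in terms of $F_e$, as in \eqref{eq:SZ}. For $\xi=\eta^2$, stability says that the left side is at least $-\int\varphi^2|\nabla\eta|^2d\mu$. Set
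\[
\cG=c\,t^{2q-1}\Big(\big(1+q(1-t)\big)V+g|\nabla\kappa|^2\Big)+q(q-1)g^2t^{2q-2}|\nabla t|^2,
\]
with $c>0$ a small dimensional constant.

\begin{lemma}[Key inequality]\label{lem:key}
If $\xi\ge0$ is supported in $\{s\ge2\Lambda D\}$, then
\begin{equation}\label{eq:key}
\int\big(\nabla\varphi\cdot\nabla(\varphi\xi)-V\varphi^2\xi+\cG\xi\big)d\mu\le C_q\int\Big[\Big(\vartheta^{1/2}\cG+\frac{\bar d\,\vartheta^q}{s^2}+a^4t^{2q-1}\Big)\xi+W|\nabla\xi|\Big]d\mu,
\end{equation}
where $W=\kappa\vartheta|\nabla\kappa|g\,t^{2q-1}$ satisfies
\begin{equation}\label{eq:W}
W\lesssim\frac{\bar d}s\qquad\text{and}\qquad W\lesssim\vartheta^{1/2}\cG^{1/2}\varphi+\frac{\bar d\,\vartheta^q}s .
\end{equation}
\end{lemma}

\begin{proof}
Insert \eqref{eq:outer} and $S_e\ge V/14-Ca^4$ in \eqref{eq:id}. Since $\kappa/\lambda=(1-t)g$ on $\{t>0\}$, the term $V\kappa/100$ is absorbed by $q(1-t)S_e$. It remains to estimate $\kappa\vartheta|\nabla\kappa||\nabla(gt^{2q-1}\xi)|$.

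When the gradient falls on $\xi$, we get $W|\nabla\xi|$. When it falls on $g$, we use $|\nabla g|^2\le V$ and $\kappa\le8g$, and get at most $C\vartheta\cG\xi$. When it falls on $t$, we get
\[
C_q\,\kappa\vartheta|\nabla\kappa|\,g\,t^{2q-2}|\nabla t|\,\xi .
\]
If $t\ge\vartheta^{1/2}$, this is at most $C_q\vartheta^{1/2}\cG\xi$. Otherwise it is at most $C_q\bar d\,\vartheta^qs^{-2}\xi$, because $|\nabla\kappa|\lesssim\bar d/s$ and $g|\nabla t|\lesssim1/s$. The same two cases give \eqref{eq:W}.
\end{proof}

Let $\cZ_r$ be a maximal $r$-separated subset of $\cZ$.

\begin{lemma}\label{lem:cacc}
There is $\Lambda_q\ge2\Lambda$ with the following property. Let $y\in\cZ$, let $R\ge C_{q,D}$, and let $\eta$ be a standard cutoff between $B_R(y)$ and $B_{2R}(y)$. Then
\[
\int_{\{s\le\Lambda D\}}\cA_e^2\eta^2+\int_{\{s\ge2\Lambda_qD\}}\cG\eta^2d\mu\le\frac C{R^2}\int_{B_{3R}(y)}\varphi^2d\mu+C_q\,\mathcal E+\frac{C_{q,D}}RN(B_{5R}(y)),
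\]
where $\mathcal E=D^{m-2}\sum_{z\in\cZ_D}\eta(z)^2$. The constants $C$, $C_q$ and $\Lambda_q$ do not depend on $D$.
\end{lemma}

\begin{proof}
Write $\eta^2=(1-\zeta)\eta^2+\zeta\eta^2$, where $\zeta=\zeta(s)$ increases from $0$ to $1$ on $[\Lambda_qD,2\Lambda_qD]$. Use \eqref{eq:id} and \eqref{eq:shell} for the first piece, and \eqref{eq:key} for the second. Then use stability. If $\Lambda_q$ is large, the terms with the factor $C_q\vartheta^{1/2}$ are absorbed, by Young's inequality in the case of $W|\nabla\eta^2|$.

To bound the other terms, cover each set $\{r\le s\le2r\}$, with $r\ge D$ dyadic, by balls of radius $cr$. Assign each ball to a nearest $z\in\cZ_D$. Each $z$ receives boundedly many balls of each size. On such a ball, $\eta^2\lesssim\eta(z)^2+r^2/R^2$, and $\int\bar d\lesssim r^n/D$ by \eqref{eq:d}.

The terms coming from \eqref{eq:shell} and from $W|\nabla\zeta|$ live in $\{\Lambda D\le s\le2\Lambda_qD\}$ and are bounded by $C_q\bar d/D^2$. So they contribute $C_qD^{m-2}\eta(z)^2$ for each $z$. The term $\bar d\,\vartheta^qs^{-2}$ contributes $\sum_rD^{m-2}(D/r)^{q-m+1}\eta(z)^2$, which has the same bound. The variation of $\eta$ produces the last term of the statement.

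It remains to bound $\int a^4t^{2q-1}\zeta\eta^2d\mu$. By \eqref{eq:lin},
\[
a^4(x)\lesssim s^{-2}\int_{\bB_{2\log^2s}(x)}V\,d\mu+s^{-100}.
\]
Also $|\nabla t|\lesssim1/(gs)\lesssim\vartheta$, since $g\ge\kappa_0/8$ on $\{t>0\}$. So for $x'$ in this ball,
\[
t(x)^{2q-1}\le C_q\,t(x')^{2q-1}+C_q(\vartheta\log^2s)^{2q-1}.
\]
The ball has volume at most $Cs$. By Fubini's theorem the integral is bounded by $C_q$ times
\[
\int_{\{s\ge\Lambda_qD/2\}}\Big[\frac{Vt^{2q-1}}s\eta^2+\Big(\frac{(\vartheta\log^2s)^{2q-1}}{s^4}+s^{-100}\Big)\eta^2+\frac{t^{2q-1}}{R^2s^3}\one_{B_{3R}(y)}\Big]d\mu .
\]
The first term is absorbed where $s\ge2\Lambda_qD$, and is $O(s^{-3})$ elsewhere. That part and the second term contribute $C_qD^{m-2}$ for each $z$, as before. For the third term use Young's inequality, $C_qs^{-3}t^{2q-1}\le\varphi^2+C_{q,D}s^{-6q}$.
\end{proof}

Define the sets of closely spaced, tilted layers
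\[
\cT_\lambda(e)=\{x\in\Omega:\ s\ge2\Lambda D,\ \kappa<\lambda g\},\qquad U(e)=\cT_2(e)\cup\{s<2\Lambda D\}.
\]
Note that $\cT_\lambda(e)\subset\cT_\lambda(0)$. Recall that $f=(\nabla u,\kappa)$.

\begin{proposition}\label{prop:thin}
If $D$ is large enough, there are $C$ and $R_1$, depending on $D$, such that for all $e$, all $y\in\cZ$ and all $R\ge R_1$,
\begin{align}
N(B_R(y))&\le CR^{-2}\,|\cT_1(e)\cap B_{CR}(y)|,\label{eq:N}\\
\int_{U(e)\cap B_R(y)}|\nabla f|^2&\le CR^{-2}\,|\cT_4(e)\cap B_{CR}(y)|.\label{eq:En}
\end{align}
\end{proposition}

\begin{proof}
Take $q=20$ and $\lambda=1$. In the next two displays we omit errors of size $C_DR^{-1}N(B_{5R}(y))$, which come from the variation of $\eta$. Let $I=\int_{\{s\le D\}}|D^2u|^2\eta^2$. By Proposition \ref{prop:growth}, for $L\le r\le D$,
\[
r^{m-2}\sum_{z\in\cZ_r}\eta(z)^2\le\omega(r)I,\qquad\text{where }\omega(r)\to0\text{ as }r\to\infty .
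\]
In particular $\mathcal E\le\omega(D)I$.

On $\{s\ge L\}$ we have $|D^2u|^2\lesssim\cA_e^2+s^{-4}$, and $\int_{\{L\le s\le D\}}s^{-4}\eta^2\lesssim\sum_rr^{-1}\omega(r)I$, the sum being over dyadic $r\ge L$. Increase $L$ so that this term can be absorbed. On $\{s\le L\}$ use Lemma \ref{lem:basic}(i) and \eqref{eq:defect}. We obtain
\[
I+\sum_{z\in\cZ}\eta(z)^2\le C\int_{\{s\le D\}}\cA_e^2\eta^2,
\]
with $C$ independent of $D$. So for large $D$ the term $C_{20}\mathcal E$ in Lemma \ref{lem:cacc} is absorbed. \emph{We fix such a $D$, and from now on constants may depend on it.}

The set $\{s<2\Lambda D\}\cap B_{3R}(y)$ has volume at most $CN(B_{5R}(y))$. Hence
\[
N(B_R(y))\le CR^{-2}|\cT_1(e)\cap B_{3R}(y)|+CR^{-1}N(B_{5R}(y)).
\]
Iterate this $n+1$ times. Since $N(B_r)\lesssim r^n$, the remainder is $O(1/R)$, which is less than half of $N(B_R(y))\ge1$. This proves \eqref{eq:N}.

For \eqref{eq:En}, use Lemma \ref{lem:cacc} with $q=20$ and $\lambda=4$. On $\cT_2(e)$ we have $t\ge1/2$ and $g\ge\kappa_0/2$, so $|\nabla f|^2\lesssim\cG$. The error terms, and the energy within bounded distance of $\cZ$, are at most $CN(B_{5R}(y))$. Apply \eqref{eq:N} to this last quantity.
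\end{proof}

\section{Proof of Theorems \ref{thm:stable} and \ref{thm:monotone}}\label{sec:proof}

Assume that $\cZ\ne\emptyset$. We first show that the defects are negligible compared with the closely spaced layers.

Put $k=\kappa_0/2$, so that $F_e>k$ on $\cT_1(e)$. Choose $\tau$ in Lemma \ref{lem:flow} so small that $\{\dist(f,f(\cT_1(e)))<\tau\}\subset U(e)$. By \eqref{eq:N} and Corollary \ref{cor:adapt}, there is $C_0$ such that for $z\in\cZ$ and $\rho\ge R_1$,
\begin{equation}\label{eq:scale}
N(B_\rho(z))\lesssim\frac1\rho\int_{U(e)\cap B_{C\rho}(z)}\Big(|\nabla f|-\frac1{C\rho}\Big)_+\qquad\text{if $e$ is $k$-adapted to }B_{C_0\rho}(z).
\end{equation}
Let $y\in\cZ$. For each dyadic $\rho\in[R_1,R]$, cover $\cZ\cap B_R(y)$ by balls $B_\rho(z)$ with bounded overlap. In each ball use an adapted direction, and recall that $U(e)\subset U(0)$. Summing over $\rho$ with \eqref{eq:sum} and \eqref{eq:En}, we find $C_1$ such that for large $r$,
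\begin{equation}\label{eq:log}
N(B_{r/C_1}(y))\lesssim\frac1{r^2\log r}\,|\cT_4(0)\cap B_r(y)| .
\end{equation}

From now on $\lambda=8$. Define
\[
Z_{e,q}(y,r)=\int_{B_r(y)\cap\{s\ge2\Lambda D\}}\varphi^2d\mu .
\]
Then $c_q|\cT_4(e)\cap B_r(y)|\le Z_{e,q}(y,r)\lesssim r^n$. By \eqref{eq:N}, there is $R_2=R_2(q)$ such that $Z_{e,q}(y,r)\ge1$ for all $y\in\cZ$ and $r\ge R_2$.

\begin{lemma}\label{lem:wall}
Given $\sigma,\theta\in(0,1/100)$ and $K\ge1$, there are $q$ and $\varepsilon>0$ with the following property. Let $e$ be a unit vector or zero, let $y\in\cZ$ and $r\ge1/\varepsilon$, and suppose that
\[
Z_{e,q}(y,r)\le KZ_{e,q}(y,\theta r),\qquad N(B_r(y))\le\varepsilon r^{-2}Z_{e,q}(y,r).
\]
Then there is a $\sigma$-wall in $B_{r/100}(y)$ that meets $B_{2\theta r}(y)$. If $e\ne0$, its normal makes an angle at least $\kappa_0/10$ with $\pm e$.
\end{lemma}

\begin{proof}
If not, there are counterexamples with $q_j\to\infty$ and with $\varepsilon_j\to0$ as fast as we like. Choose $L_j\ge2\Lambda_{q_j}D$ so large that $C_{q_j}\vartheta^{1/2}\to0$ on $\{s\ge L_j\}$. Multiply $\varphi$ by a cutoff in $s$ that increases from $0$ to $1$ on $[L_j,2L_j]$. This changes all the integrals below by at most $C(q_j,L_j)N(B_r(y))$, which is negligible if $\varepsilon_j$ is small.

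Rescale $B_r(y)$ to $B_1$, keeping $\nabla u$ unchanged, and normalize volumes so that $Z_{e,q}(y,r)=1$. On the support of $\varphi$ we have $v\to1$ and $1-t\ge\kappa_0/8$. Also
\[
|\nabla\varphi|^2\le(1+q^{-1/2})q^2g^2t^{2q-2}|\nabla t|^2+2q^{1/2}t^{2q}V .
\]
Therefore $\cG\ge(1-o(1))|\nabla\varphi|^2+cq\,V\varphi^2$. Lemma \ref{lem:cacc} gives
\begin{equation}\label{eq:flat}
\int_{B_{1/5}}|\nabla\varphi|^2\le C,\qquad\int_{B_{1/5}}|D^2u|^2\varphi^2\to0 .
\end{equation}
Now use \eqref{eq:key}, bounding its right side as in the proof of Lemma \ref{lem:cacc}. We get
\begin{equation}\label{eq:sub}
-\int\nabla\varphi^2\cdot\nabla\xi\,d\mu\ge(4-o(1))\int|\nabla\varphi|^2\xi\,d\mu-o(1),
\end{equation}
uniformly over all $\xi$ supported in $B_{1/5}$ with $0\le\xi\le1$ and $|\nabla\xi|\le1+|D^2u|$.

\emph{Localization near a hyperplane.} The map $Y=(\nabla u,\,x\cdot\nabla u-u)$ records the tangent plane of the level set, and $|\nabla Y|\lesssim|D^2u|$. Take a partition of unity $\{\chi_i^2\}$ of $\R^{n+1}$ at a scale $\omega_j$, where $\omega_j\to0$ so slowly that the errors in \eqref{eq:flat} and \eqref{eq:sub} are $o(\omega_j^{n+5})$.

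We have $\int_{B_\theta}\varphi^2\ge1/(2K)$, and $O(\omega_j^{-n-1})$ cells are relevant. So for some $i$ the function $\psi=\varphi\,\chi_i(Y)$ satisfies
\[
\int_{B_\theta}\psi^2\ge c_K\int_{B_{1/5}}\big(\psi^2+|\nabla\psi|^2\big)+c_K\omega_j^{n+1}.
\]
Renormalize volumes so that the left side is $1$. The support of $\psi$ lies within $C\omega_j$ of a hyperplane $\Pi_j$, and on it $\nu$ is within $C\omega_j$ of the normal of $\Pi_j$. This hyperplane meets $B_{2\theta}$. If $e\ne0$, its normal has the required angle, since $g\ge\kappa_0/8$ on the support of $\psi$.

Choose coordinates with $\Pi_j=\{x_n=0\}$ and with the origin at the projection of $y$. On the disc $B'_{1/10}$ define
\[
\Psi_j(x')=\int\psi^2\,|\partial_nu|\,dx_n .
\]
The fields $\partial_nu\,e_i-\partial_iu\,e_n$ are divergence free and tangent to $\partial\Omega$. Hence
\[
\partial_i\Psi_j=\pm\int\big(\partial_nu\,\partial_i\psi^2-\partial_iu\,\partial_n\psi^2\big)dx_n .
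\]
Thus $|\nabla\sqrt{\Psi_j}|^2\le(1+o(1))\int|\nabla\psi|^2dx_n$, and $\sqrt{\Psi_j}$ is bounded in $H^1$. Along a subsequence $\Psi_j\to\Psi\not\equiv0$ in $L^1$.

Apply \eqref{eq:sub} to a multiple of $\xi=\eta(x')\chi_i(Y)^2$. By \eqref{eq:flat}, derivatives of $\chi_i(Y)$ are negligible. Lower semicontinuity gives
\[
\Delta\Psi\ge4|\nabla\sqrt\Psi|^2 .
\]
So $\log(\Psi+\delta)$ is subharmonic for every $\delta>0$. Hence $\log\Psi$ is subharmonic and belongs to $W^{1,1}_{\rm loc}$.

\emph{The hyperplane is a wall.} Fix a frame with $e_n\perp\Pi_j$, and work in the disc $B'_{1/20}$. Outside a set of slices of arbitrarily small measure, the following hold, with $c',C'$ independent of the frame and of $j$:
\[
\Psi\ge c'\ \text{ on the line of the slice},\qquad\int_{\rm slice}|\nabla\psi|^2\le C',\qquad\int_{\rm line}|\Psi_j-\Psi|=o(1).
\]
The first property comes from $\log\Psi\in W^{1,1}$.

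Let $I$ be an interval of length $2\ell$ on such a line. Suppose that no level arc inside $\{\psi\ne0\}$ is a graph over all of $I$. Then $\psi$ drops to zero over $I$ along every level arc. By the coarea formula,
\[
\sup_I\Psi_j\lesssim\int_I\!\int|\nabla\psi^2|\,dx_ndx_1\lesssim\Big(C'\int_I\Psi_j\Big)^{1/2}.
\]
So the mean of $\Psi_j$ on $I$ is at most $CC'\ell$. This is false if $\ell$ is fixed small and $j$ is large. The arcs found in this way have height and slope $O(\omega_j)$. Thus $\Pi_j$ is a $\sigma$-wall for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We continue to assume that $\cZ\ne\emptyset$.

\emph{Choice of constants.} Let $\alpha=\kappa_0/100$, and let $\mathcal N$ be a finite $\alpha$-net of the unit sphere. Choose $\sigma_1\le\sigma_k$ so that the angle in Lemma \ref{lem:cross} is at most $\alpha$. The other constants are chosen in this order:
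\begin{enumerate}
\item $\gamma$ and $\delta$ small, and then $K$ large;
\item $q_1,\varepsilon_1$ from Lemma \ref{lem:wall}, with the parameters $\sigma_1$, $\sigma_1/200$ and $(\sigma_1\gamma/400)^{-K}$;
\item $\theta\ll\gamma$ small, and then $\sigma_2$ small;
\item $q_2,\varepsilon_2$ from Lemma \ref{lem:wall}, with the parameters $\sigma_2$, $\theta^2$ and $(\theta^2/(2C_1))^{-K}$;
\item $r$ large.
\end{enumerate}

\emph{Choice of a point and a scale.} Call $y\in\cZ$ \emph{good} at the dyadic scale $r$ if
\[
Z(y,2^{-i}r)\ge2^{-iK}Z(y,r)\qquad\text{whenever }2^{-i}r\ge\max\{R_2(q_1),R_2(q_2)\},
\]
for $Z=Z_{0,q_2}$ and for each $Z=Z_{e,q_1}$ with $e\in\mathcal N$. Each of these functions is nondecreasing in the radius and lies between $1$ and $Cr^n$. So the dyadic scales up to $2^J$ at which one of them fails are covered by disjoint intervals of total length at most $(nJ+C)/K$. For large $K$ and $J$, each defect is therefore bad at no more than a fraction $\delta$ of the large dyadic scales up to $2^J$.

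By polynomial growth, there is $R$ with $0<N(B_{R+2^J})\le2N(B_R)$. By averaging, there is a large dyadic $r\le2^J$ at which at most $2\delta N(B_R)$ defects in $B_{R+2^J}$ are bad. Cover the good defects in $B_R$ by balls of radius $\gamma r$, centered at good defects, with bounded overlap. If $\delta$ is small, one of the centers $y$ has the property that
\begin{equation}\label{eq:half}
\text{at least half of the defects in $B_{\gamma r}(y)$ are good.}
\end{equation}

\emph{The first wall.} Let $z$ be a good defect. By \eqref{eq:log}, Lemma \ref{lem:wall} applies at $z$, with $e=0$, $q=q_2$ and radius $r/C_1$, provided $r$ is large. It gives a $\sigma_2$-wall $\Pi(z)$ in $B_{r/(100C_1)}(z)$ that passes within $2\theta^2r$ of $z$. If $\gamma$ is small and $z\in B_{\gamma r}(y)$, Lemma \ref{lem:cross} shows that $\Pi(z)$ and $\Pi(y)$ make an angle at most $\alpha$.

Choose $e\in\mathcal N$ within an angle $\alpha$ of the normal of $\Pi(y)$. Since $2\alpha\le k/4$, Corollary \ref{cor:adapt} shows that this single direction $e$ is $k$-adapted to $B_{C_0\rho}(z)$, for every good $z\in B_{\gamma r}(y)$ and every $\rho\in[\theta r,\gamma r]$.

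For each dyadic $\rho$ in this range, cover these defects by balls $B_\rho(z)$ and apply \eqref{eq:scale}. Sum over $\rho$, using \eqref{eq:sum}, \eqref{eq:En} and \eqref{eq:half}. We obtain
\[
N(B_{\gamma r}(y))\,\log(\gamma/\theta)\lesssim(\gamma r)^{-2}|\cT_4(e)\cap B_r(y)|\le C(q_1,\gamma,K)\,(\gamma r)^{-2}Z_{e,q_1}(y,\gamma r).
\]
The last step uses that $y$ is good. If $\theta$ is small, then $N(B_{\gamma r}(y))\le\varepsilon_1(\gamma r)^{-2}Z_{e,q_1}(y,\gamma r)$.

\emph{The second wall.} Lemma \ref{lem:wall} now applies at $y$, with this direction $e$, with $q=q_1$ and with radius $\gamma r$. It gives a $\sigma_1$-wall in $B_{\gamma r/100}(y)$ that meets $B_{\sigma_1\gamma r/100}(y)$. Its normal makes an angle at least $10\alpha$ with $\pm e$. But $\Pi(y)$ is also a $\sigma_1$-wall in that ball, it meets the same smaller ball, and its normal is within $\alpha$ of $e$. This contradicts Lemma \ref{lem:cross}.

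Hence $\cZ=\emptyset$, and Lemma \ref{lem:layers} gives $D^2u=0$ in $\Omega$. Each component of $\Omega$ is then a slab of width two on which $u$ is affine. These slabs are disjoint, so they are parallel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
Monotone solutions are stable, and the proof above includes the monotone case in $\R^8$. So $\Omega$ is a union of parallel slabs on which $u$ is affine. Since $\partial_nu>0$ in $\Omega$, every line in the direction $x_n$ crosses all the slabs, and $u$ increases by $2$ across each of them. Hence there is exactly one slab.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AC} L. Ambrosio and X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi, \emph{J. Amer. Math. Soc.} 13 (2000).
\bibitem{An} J. An, Second order estimates for a free boundary phase transition, arXiv:2507.03810.
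\bibitem{AT} J. An-Lacroix and K. Tashiro, Varifold convergence of free boundary Allen--Cahn equation, arXiv:2511.01204.
\bibitem{Bel} C. Bellettini, Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi, \emph{Invent. Math.} 240 (2025).
\bibitem{BG} E. Bombieri and E. Giusti, Harnack's inequality for elliptic differential equations on minimal surfaces, \emph{Invent. Math.} 15 (1972).
\bibitem{CC} L. Caffarelli and A. C\'ordoba, Uniform convergence of a singular perturbation problem, \emph{Comm. Pure Appl. Math.} 48 (1995).
\bibitem{CSZ} H.-D. Cao, Y. Shen and S. Zhu, The structure of stable minimal hypersurfaces in $\R^{n+1}$, \emph{Math. Res. Lett.} 4 (1997).
\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon and J. Serra, Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.
\bibitem{CFFS} H. Chan, X. Fern\'andez-Real, A. Figalli and J. Serra, Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional, arXiv:2503.21245.
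\bibitem{CL} O. Chodosh and C. Li, Stable minimal hypersurfaces in $\R^4$, \emph{Acta Math.} 233 (2024).
\bibitem{CLMS} O. Chodosh, C. Li, P. Minter and D. Stryker, Stable minimal hypersurfaces in $\R^5$, arXiv:2401.01492.
\bibitem{CM} O. Chodosh and C. Mantoulidis, Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates, \emph{Ann. of Math.} 191 (2020).
\bibitem{DG} E. De Giorgi, Convergence problems for functionals and operators, in \emph{Recent Methods in Nonlinear Analysis (Rome, 1978)}, Pitagora, 1979.
\bibitem{DS} D. De Silva, Free boundary regularity for a problem with right hand side, \emph{Interfaces Free Bound.} 13 (2011).
\bibitem{DSJ} D. De Silva and D. Jerison, A singular energy minimizing free boundary, \emph{J. Reine Angew. Math.} 635 (2009).
\bibitem{FRS} X. Fern\'andez-Real and J. Serra, The stability conjecture for the Bernoulli problem in dimension four, arXiv:2609.05669.
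\bibitem{FSS} E. Florit-Simon and J. Serra, On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$, arXiv:2509.02739.
\bibitem{GG} N. Ghoussoub and C. Gui, On a conjecture of De Giorgi and some related problems, \emph{Math. Ann.} 311 (1998).
\bibitem{HLW} H. Hong, H. Li and G. Wang, The stable Bernstein theorem in $\R^7$, arXiv:2609.15720.
\bibitem{Kam} N. Kamburov, A free boundary variant of a conjecture of De Giorgi, \emph{Comm. Partial Differential Equations} 38 (2013).
\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, \emph{Ann. Scuola Norm. Sup. Pisa} 4 (1977).
\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$, arXiv:2609.21680.
\bibitem{LWW} Y. Liu, K. Wang and J. Wei, On a free boundary problem and minimal surfaces, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).
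\bibitem{LZ} Z. Long and J. Zhou, Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem, arXiv:2611.22799.
\bibitem{Maz} L. Mazet, Stable minimal hypersurfaces in $\R^6$, arXiv:2405.14676.
\bibitem{MS} J. Michael and L. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, \emph{Comm. Pure Appl. Math.} 26 (1973).
\bibitem{OAI} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{Savin} O. Savin, Regularity of flat level sets in phase transitions, \emph{Ann. of Math.} 169 (2009).
\bibitem{SS} R. Schoen and L. Simon, Regularity of stable minimal hypersurfaces, \emph{Comm. Pure Appl. Math.} 34 (1981).
\bibitem{SY} R. Schoen and S.-T. Yau, Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature, \emph{Comment. Math. Helv.} 51 (1976).
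\bibitem{Simons} J. Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.} 88 (1968).
\bibitem{SZ} P. Sternberg and K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, \emph{Arch. Rational Mech. Anal.} 141 (1998).
\bibitem{WW} K. Wang and J. Wei, Second order estimate on transition layers, \emph{Adv. Math.} 358 (2019).
\end{thebibliography}

\end{document}
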